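\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=2.6cm]{geometry}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\im}{\mathrm i}
\newcommand{\cT}{\mathcal T}
\newcommand{\cR}{\mathcal R}
\newcommand{\cA}{\mathcal A}
\newcommand{\cC}{\mathcal C}
\newcommand{\ts}{\tilde\sigma}
\newcommand{\tz}{\tilde\zeta}
\newcommand{\Ric}{\operatorname{Ric}}

\title{Generalized Symmetries of Massless Free Fields\\ on Stationary Vacuum Spacetimes}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We determine the conformal Killing tensors of every rank, and the generalized symmetries of every order of massless free fields of spin $s\le1$, on all stationary, asymptotically flat vacuum spacetimes of nonzero mass other than Kerr. Axial symmetry is not assumed. A single conformal Killing tensor that is not a power of the stationary Killing vector is shown to force axial symmetry, and one that is not a polynomial in Killing vectors to force the Kerr metric. In particular, Kerr is the only such spacetime on which the wave equation, the Dirac--Weyl equation or Maxwell's equations can have a hidden symmetry, and the only one whose geodesic flow is integrable by polynomial integrals.
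\end{abstract}

\section{Introduction}

The generalized symmetries of a linear field equation govern its higher conservation laws and its separable solutions. For massless free fields on Minkowski space they were classified by Pohjanpelto and Anco \cite{PA}, who showed that their leading coefficients are Killing spinors and that all of them arise from the conformal and chiral symmetries. That classification carries over to conformally flat spacetimes. Among curved vacuum spacetimes the basic example is the Kerr metric. Its Killing tensor \cite{Carter,WP} makes the geodesic flow integrable and gives second order symmetries of the field equations that do not come from isometries \cite{KMW,ABB}. It is natural to ask whether the gravitational field of any other isolated body has such a hidden symmetry, possibly of high order.

Earlier work on this question restricts either the order of the symmetry or the metric. A Killing spinor of valence two, with suitable side conditions, characterizes Kerr \cite{Mars,BVK}. Numerical experiments of Brink \cite{Brink} suggested that other stationary axisymmetric vacuum metrics might have Killing tensors of higher rank. For the Zipoy--Voorhees metric with $\delta=2$ this was excluded up to rank $6$ by Kruglikov and Matveev \cite{KM}, up to rank $11$ by Vollmer \cite{Vollmer2}, and for meromorphic integrals by Maciejewski, Przybylska and Stachowiak \cite{MPS}. Static axisymmetric metrics have been treated in rank three \cite{Vollmer1} and in rank two \cite{Kokkinos}. Markakis \cite{Markakis} solved the Newtonian problem in degrees two and four, and stated the conjecture that Kerr is the only integrable stationary axisymmetric vacuum spacetime. All of these results on higher rank assume axial symmetry.

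In this paper we answer the question for all ranks and for all stationary, asymptotically flat vacuum spacetimes of nonzero mass. There are two main results. The first, Theorem~\ref{T:axi}, is a rigidity theorem: one time-independent conformal Killing tensor that is not a power of the stationary Killing vector implies that the spacetime is axisymmetric. The second, Theorem~\ref{T:main}, says that unless the metric is Kerr, every conformal Killing tensor is a polynomial in the stationary Killing vector and the axial one, if the latter exists. Only a neighbourhood of infinity enters, so the results apply to the exterior of a star as well as to that of a black hole. They lead to a complete list of the generalized symmetries of massless fields of spin $s\le1$.

The proof uses the complex null cone of the point at spatial infinity. The restriction of the Ernst potential to this cone encodes the multipole moments, an idea due to B\"ackdahl and Herberthson \cite{BH} and to Friedrich \cite{Friedrich}; see also \cite{Acena}. A polynomial integral must be invariant under the monodromy of null geodesics around the cone, in the spirit of Ziglin \cite{Ziglin}, and it must remain polynomial after scattering. We extract both conditions by a scaling about one generator of the cone, similar to a Penrose limit, using the minitwistor coordinates \cite{Hitchin} on the space of lines. The main difficulty is that without axial symmetry the limit of an integral is in general a power of a Killing vector of the limit, and then satisfies both conditions automatically. We overcome this by comparing the metric with an osculating axisymmetric one. The obstruction is the third derivative of a function of one variable, and it vanishes identically only in the axisymmetric case.

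The paper is organized as follows. Section~\ref{S:prelim} describes stationary ends, their multipole moments and the scaling. Section~\ref{S:main} contains the classification of conformal Killing tensors. In Section~\ref{S:fields} we deduce the classification of generalized symmetries, and in Section~\ref{S:appl} we write it out for Maxwell's equations and the Dirac operator.

\section{Preliminaries}\label{S:prelim}

A stationary metric on $\mathbb R\times\Sigma$ has the form $g=-f(dt-A)^2+f^{-1}h$. In terms of the twist potential $\psi$ and the Ernst potential $\xi=(1-f-\im\psi)/(1+f+\im\psi)$, the vacuum equations are \cite{Exact}
\begin{equation}\label{E:vac}
\Ric_h=\frac{2\,d\xi\,d\bar\xi}{(1-\xi\bar\xi)^2},\qquad
\Delta_h\xi=-\frac{2\bar\xi\,\langle d\xi,d\xi\rangle_h}{1-\xi\bar\xi},\qquad
dA=f^{-2}*_hd\psi .
\end{equation}
We call a solution an \emph{end of mass $M$}, where $M\ne0$ is real, if $\Sigma$ is a punctured ball with coordinates $y\in\mathbb R^3$ in which $|y|^4h$ and $\eta=\xi/|y|$ extend analytically to $y=0$, with values $dy^2$ and $M$ there. Every stationary vacuum spacetime of nonzero mass that is asymptotically flat in the usual sense contains such an end. Indeed, Beig and Simon \cite{BS} and Kundu \cite{Kundu} proved that
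\[
\Omega=\xi\bar\xi,\qquad e^{\im\theta}=\xi/|\xi|,\qquad \tilde h=\Omega^2h
\]
are analytic at infinity, and the Morse lemma applied to $\Omega$ gives the chart. We shrink $\Sigma$ whenever convenient. A \emph{Kerr end} may have any mass $M\neq0$ and any real rotation parameter, including zero.

The asymptotically Cartesian coordinates are $x=y/|y|^2$, with $r=|x|$. As $M$ is real, $dA$ is a sum of homogeneous forms of negative degree, and we fix $A$ by applying the radial homotopy formula to each of them. Let $\cR$ be the ring generated by $|y|^{-1}$, $\log|y|$ and the functions analytic at $y=0$. A bar on a series conjugates its coefficients.

Write $E=-p_t$, let $p$ be the spatial momentum, and put $J=x\times p$. The null covectors are the zeros of
\[
H=h^{ij}(p_i-EA_i)(p_j-EA_j)-E^2f^{-2}.
\]
An \emph{integral of rank $k$} is a complex homogeneous polynomial of degree $k$ in $(p,E)$, taken modulo $H$, that is constant along null geodesics. This is the same as a conformal Killing tensor. Likewise, a Killing spinor of type $(k,l)$ is a polynomial of bidegree $(k,l)$ in a spinor $o$ and its conjugate $\bar o$ that is constant along null geodesics with parallel tangent spinor \cite{PR}.

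We use two standard facts, valid in dimension at least three \cite{BCEG,Eastwood}. First, the conformal Killing operator is of finite type. That is, the derivatives of order $2k+1$ of a trace-free symmetric tensor of rank $k$ are linear combinations of its lower derivatives and of derivatives of its trace-free symmetrized gradient, with coefficients formed from the metric. Hence integrals of a given rank form a finite-dimensional space and obey unique continuation. Second, in flat space every conformal Killing tensor is a polynomial in conformal Killing vectors.

If the end is axisymmetric, let $\ell$ be the momentum of an axial Killing vector and put $\cT=\mathbb C[E,\ell]$. Otherwise put $\cT=\mathbb C[E]$.

\begin{lemma}\label{L:factor}
If $\kappa\ne0$ is a Killing spinor of type $(k,l)$ and $\kappa\bar\kappa\in\cT$, then $k=l$ and $\kappa\in\cT$.
\end{lemma}

\begin{proof}
The product $\kappa\bar\kappa$ splits into factors $aE+b\ell$. Each is the momentum of a complex Killing vector that is non-null on a dense open set, and there it is an irreducible polynomial in $(o,\bar o)$. So on some open set $\kappa$ is a function times a product of some of these factors, and $k=l$. The function is constant along all null geodesics, hence constant. Unique continuation completes the proof.
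\end{proof}

\begin{lemma}\label{L:expansion}
Let $F$ be a $t$-independent homogeneous polynomial in $(p,E)$ with $\{H,F\}\in\cR[p,E]$ modulo $H$. Then $F\in\cR[p,E]$ modulo $H$. If $F$ is an integral, then $F_0=F|_{E=0}$ is a conformal Killing tensor of $\tilde h$ that is analytic at $y=0$.
\end{lemma}

\begin{proof}
Write $F=\sum E^jT_j(p-EA)$ with $T_j$ trace-free for $\tilde h$. The hypothesis expresses the trace-free symmetrized gradient of $T_j$ through $T_{j-1}$, $T_{j-2}$ and $\nabla T_{j-2}$, with coefficients and an inhomogeneous term in $\cR$. By induction and finite type, the vector $\Psi$ of derivatives of $T_j$ satisfies $d\Psi=\Gamma\Psi+\Theta$, where $\Gamma$ is analytic and $\Theta$ has coefficients in $\cR$. After an analytic change of frame, $\Gamma(y\cdot\partial_y)=0$. Since $y\cdot\partial_y$ maps $\cR$ onto itself, $\Psi=\Psi_1+c(y/|y|)$ with $\Psi_1\in\cR$. The leading homogeneous term of $dc-\Gamma c$ shows that $dc$ is a polynomial one-form on the sphere. So $c$ is a polynomial and $\Psi\in\cR$. If $\Theta=0$, the same argument shows that $\Psi$ is constant in this frame.
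\end{proof}

The next lemma is a form of the multipole expansion of Simon and Beig \cite{SB}.

\begin{lemma}\label{L:normal}
Write $\eta=\sum Q_l+|y|^2\eta'$, with $Q_l$ harmonic of degree $l$. After a formal change of $y$ that preserves the ideal $(|y|^2)$, we have $Q_1+\bar Q_1=0$, and the Taylor coefficients of $|y|^4h-dy^2$ and $\eta'$ are universal polynomials in the $Q_l$ and $\bar Q_l$, without constant or linear terms, and equivariant under rotations and dilations. Ends with the same $Q_l$ are isometric. If the $Q_l$ are invariant under the rotations about an axis, the end is axisymmetric.
\end{lemma}

\begin{proof}
Let $h_n$ and $\xi_n$ be the terms of order $r^{-n}$ in $h$ and $\xi$. Equations \eqref{E:vac} give the linearized Ricci tensor of $h_n$ and the flat Laplacian of $\xi_n$ as universal polynomials, at least quadratic, in the terms of lower order. The Laplacian determines $\xi_n$ up to $|y|Q_{n-1}$.

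Suppose that the linearized Ricci tensor of $h_n$ vanishes. In dimension three this means that $h_n$ is the Lie derivative of the flat metric $|y|^{-4}dy^2$ along a vector field $Z$. By finite type, $Z$ is polynomial in $y$, and we may take it homogeneous of degree $n+1$. The trace shows that $|y|^2$ divides $y\cdot Z$. Using the flows of such fields, we place each $h_n$ in turn in a fixed rotation-invariant complement of this kernel. After the step $n=1$ we also translate $x$ to remove $Q_1+\bar Q_1$. On the complement the linearized Ricci operator has an equivariant left inverse, and the polynomial formulas follow by induction.

Finally, a formal isometry between analytic metrics $\tilde h$ is linear in their normal coordinates, so it converges. This gives the last two assertions.
\end{proof}

Unless stated otherwise we work in these formal coordinates. The universal formulas define $H$ for arbitrary complex data $Q_l$, $\bar Q_l$ with $Q_0=\bar Q_0$, equivariantly under complex rotations. Parametrize null vectors by $m(\zeta)=(1-\zeta^2,\im(1+\zeta^2),2\zeta)$, so that $m(\zeta)\cdot m(\tz)=-2(\zeta-\tz)^2$. Put $q_l(\zeta)=l!\,Q_l(m(\zeta))/(2^l(\frac12)_l)$ and
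\begin{equation}\label{E:data}
\alpha(w,\zeta)=w^{-1/2}\eta\Big(\frac{m(\zeta)}{2w}\Big)=\sum_{l\ge0}\frac{(\frac12)_l}{l!}\frac{q_l(\zeta)}{w^{l+1/2}},\qquad
\chi(\sigma,\zeta)=-M\log\sigma+\sum_{l\ge1}\frac{q_l(\zeta)}{l\,\sigma^l}.
\end{equation}
Define $\bar q_l$, $\bar\alpha$, $\bar\chi$ in the same way from the $\bar Q_l$, and let $B=\alpha\bar\alpha=M^2/w+\cdots$. The harmonic function $M/|x-c|$ has $\alpha=M(w-c\cdot m)^{-1/2}$ and $\chi=-M\log(\sigma-c\cdot m)$.

\medskip\noindent\textbf{Weights.}
Fix a value of $\zeta$, called the \emph{base point}, and move it to $0$ by the complex rotation $\zeta\mapsto\zeta+\mathrm{const}$. For a vector $a$ write $a\cdot m(\zeta)=a_0+a_1\zeta+a_2\zeta^2$. Give $x_j$ weight $j$, give $p_j$ weight $j-1$, give $r$ weight $1$, and give $E$ and $\log r$ weight $0$. Then $J_j$ has weight $j$, $y_j$ has weight $j-2$, and the Poisson bracket lowers weight by one.

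We work with series in decreasing powers of $r$ whose weights are bounded above. These include the expansions of elements of $\cR[p,E]$. The component of highest weight is the \emph{top part}. A class modulo $H$ is represented by its remainder of degree at most one in $E$.

The grading is generated by a dilation together with a complex rotation. By Lemma~\ref{L:normal}, a term of $H$ that is a monomial in the coefficients of $\zeta^{j_1},\dots,\zeta^{j_n}$ in the $q_l$, $\bar q_l$ therefore has weight $-\sum(1+j_i)$. So the top part of $H$ is $H^0=p^2-E^2$, and $h^{ij}p_ip_j-p^2$ has weight at most $-2$.

For a complex vector $e$ with $e\cdot m(0)=1$, let $H^e$, $h^e$, $\chi^e$ be formed from the data $q_l(0)(e\cdot m(\zeta))^l$ and $\bar q_l(0)(e\cdot m(\zeta))^l$. By equivariance, $H^e$ commutes with $\ell_e=e\cdot J$, whose top part is a nonzero multiple of $J_2$. We say that $e$ has \emph{contact $d$} if these data agree with the $q_l$, $\bar q_l$ modulo $\zeta^d$. Every $e$ has contact $1$. If $e$ has contact $d$, then:
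\begin{itemize}
\item $H-H^e$ has weight at most $-1-d$, and its component of that weight comes from the part of $H$ linear in the data;
\item $(H-H^e)|_{E=0}$ has weight at most $-2-d$.
\end{itemize}

\medskip\noindent\textbf{Lines.}
The trajectories of $H^0$ are the lines $x=b+\lambda n$, $p=En$, with $n^2=1$ and $b\cdot n=0$. Write
\[
n=(1-\zeta\tz,\ \im(1+\zeta\tz),\ \zeta+\tz)/\delta,\qquad\delta=\zeta-\tz,\qquad\sigma=x\cdot m(\zeta),\qquad\ts=x\cdot m(\tz).
\]
Both null vectors are orthogonal to $n$, and $(\sigma,\zeta,\ts,\tz)$ are coordinates on the space of lines. Here $\sigma,\ts$ have weight $0$ and $\zeta,\tz$ have weight $-1$. From $p\cdot m'(\tz)=2E=-p\cdot m'(\zeta)$ one finds that the nonzero brackets are
\begin{equation}\label{E:brackets}
\{\sigma,\tz\}=-\{\ts,\zeta\}=\delta^2/E,\qquad\{\sigma,\ts\}=2\delta(\sigma-\ts)/E .
\end{equation}
Moreover $J_2$ is a constant multiple of $EL$, where $L=(\sigma-\ts)/\delta^2$. It commutes with $\sigma$ and $\ts$, and it translates $\zeta$ and $\tz$ equally. Let $\cA$ be the algebra of polynomials in $E$, $p$ and $J$.

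\begin{lemma}\label{L:flat}
An element $Y\in\mathbb C[x,r^{-1},\log r][p,E]$ that is constant along the lines belongs to $\cA$ modulo $H^0$.
\end{lemma}

\begin{proof}
It equals the constant term of its expansion as $\lambda\to\infty$, which is a polynomial in $E$, $n=p/E$ and $b=p\times J/E^2$. So $E^jY=a\in\cA$ for some $j$. If $j\ge1$, then $a$ vanishes on the variety $E=0$, $p^2=0$, $p\cdot J=0$. This complete intersection is irreducible and generically smooth, hence reduced. So a factor $E$ can be cancelled.
\end{proof}

\section{Main results}\label{S:main}

Until Theorem~\ref{T:main}, all integrals are independent of $t$. The operator $N=\partial/\partial\log|y|$ maps integrals to integrals and is nilpotent on each of them. So if there is an integral outside $\cT$, there is one with $NF\in\cT$. Whenever $F_0\in\cT$, we can subtract a multiple of $\ell^k$, if there is an axis, and divide by $E$. This process ends with a \emph{reduced} integral, by which we mean one of rank $k\ge1$ with $NF\in\cT$ and $F_0\notin\cT$.

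Let $\cC$ be the complex cone $|y|^2=0$, parametrized by $y=m(\zeta)/2w$. Let $\pi$ and $\mu$ be the momenta conjugate to $w$ and $\zeta$. We shall see that $\cC$ is null, so that a generic covector on $\cC$ has a unique null extension. Thus $F_0$ defines a function $G$ on $T^*\cC$, which is a Laurent polynomial in $\pi$.

\begin{proposition}\label{P:residue}
If $NF\in\cT$, then $G$ commutes with $W=\pi/B(w,\zeta)$. If in addition $F_0\ne0$, then the term of $F$ of highest degree in $r$ is a nonzero polynomial $P(J)$ of degree $k$.
\end{proposition}

\begin{proof}
We begin in the analytic chart. In terms of $\tilde h$, the first of equations \eqref{E:vac} reads
\[
\Ric_{\tilde h}+\frac{\nabla d\Omega}{\Omega}+\Big(\frac{\Delta\Omega}{\Omega}-\frac{2|d\Omega|^2}{\Omega^2}\Big)\tilde h=\frac1{(1-\Omega)^2}\Big(\frac{d\Omega^2}{2\Omega}+2\Omega\,d\theta^2\Big).
\]
Hence $\cC$ is null, and $\Omega''=\frac12\Omega'^2$ at the point where an affinely parametrized null geodesic of $\tilde h$ crosses it.

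Near a smooth point of $\cC$ choose holomorphic coordinates $(U,w_1,w_2)$ such that $U$ vanishes on $\cC$, the level surfaces of $U$ are null, and $w_2$ is constant on their generators. Then $|p|^2=Cp_U\pi_1+C'(\pi_1,\pi_2)$, with $C\ne0$ and $C'$ a quadratic form. We have
\[
f^{-2}d\psi=\im\big[(1+\bar\xi)^2d\xi-(1+\xi)^2d\bar\xi\,\big]/(1-\Omega)^2 .
\]
The part of this that is even in $\Omega^{1/2}$ is $-4\Omega\,d\theta/(1-\Omega)^2$, and the odd part is $-\Omega^{-1/2}\sin\theta\,d\Omega+O(U^{1/2})$. On one-forms $*_h=\Omega^{-1}*_{\tilde h}$, and $*_{\tilde h}dU=\pm\im\,dU\wedge dw_2/|dw_2|$. Integrating $dA$ in $w_1$ and then in $U$, we obtain a local potential with
\[
A_1=0,\qquad A_U=O(U^{-1/2}),\qquad A_2=\pm2\im\,\Omega^{-1/2}\sin\theta/|dw_2|+O(1).
\]
In this gauge the equation $H=0$ becomes $p_U+K_0+EK_1+E^2K_2=0$. Here $K_0$ is holomorphic and $K_1=O(U^{-1/2})$. Along the geodesics with $E=0$ and affine parameter $\lambda$,
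\[
K_2\,dU=\tfrac12\big(|A|^2-\Omega^{-2}f^{-2}\big)\,d\lambda .
\]
Now $|A|^2=-4\Omega^{-1}\sin^2\theta+O(U^{-1/2})$ and $f^{-2}=1+4\Omega^{1/2}\cos\theta+4\Omega(1+\cos^2\theta)+\cdots$. The coefficient of $dU/U$ is therefore the residue of $-\frac12(\Omega^{-2}+8\Omega^{-1})d\lambda$, namely
\[
\frac12\Big(\frac{\Omega''}{\Omega'^3}-\frac8{\Omega'}\Big)=-\frac{15}{4\Omega'} .
\]

Use $U$ as time, and the values at $U=0$ along the flow of $K_0$ as canonical coordinates. Then $F=G+EF_1+E^2F_2+\cdots$, with
\[
\partial_UF_1=-\{G,K_1\},\qquad\partial_UF_2=-\{F_1,K_1\}-\{G,K_2\}.
\]
So $F_1$ is bounded, and the coefficient of $\log U$ in $F_2$ is $\frac{15}4\{G,1/\Omega'\}$. Since $NF\in\cT$, this coefficient commutes with $\Omega'$. The function $\Omega'$ on $T^*\cC$ is the momentum of the vector field $X=\nabla\Omega$, which is tangent to $\cC$. Thus $X^2G=0$, where $X$ acts by its cotangent lift.

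We now pass to the coordinates of Lemma~\ref{L:normal}. The tensor $|y|^4h-dy^2$ has weight at most $-4$. On the generator through the base point only $y_2$, of weight $0$, is nonzero. So there this tensor is a multiple of $dy_0^2$, the square of the conormal of $\cC$. As the base point is arbitrary,
\begin{equation}\label{E:cone}
\tilde h|_{\cC}=(\eta\bar\eta)^2dy^2|_{\cC},\qquad X=2(\eta\bar\eta)^{-1}y\cdot\partial_y=-2B^{-1}\partial_w .
\end{equation}
In the coordinate $\exp(M^{-2}\int B\,dw)=w+\cdots$ the field $X$ is a multiple of the Euler field, so it acts diagonally on Laurent series. Hence $XG=0$, which is the first assertion.

It follows that the leading homogeneous term of $F_0$ is invariant under dilations, that is, of degree $k$ in $x$. The leading term of $F$ lies in $\cA$ by Lemma~\ref{L:flat}. An element of $\cA$ of rank $k$ has degree at most $k$ in $x$, and those homogeneous of degree $k$ are the polynomials in $J$.
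\end{proof}

The second condition comes from scattering. From now on $\chi_\sigma$ and $\bar\chi_{\ts}$ denote the derivatives of $\chi(\sigma,0)$ and $\bar\chi(\ts,0)$. If $e$ has contact $d$, define $\omega$ and $\bar\omega$ by $\chi-\chi^e=\zeta^d\omega(\sigma)+O(\zeta^{d+1})$ and its barred analogue.

\begin{proposition}\label{P:scatter}
Let $F$ be an integral and let $e$ have contact $d$. Let $\Pi$ be a polynomial in $E$ and $\ell_e$ whose top part $\Pi^0$ has weight $\nu+d$, and put $Z=\{\Pi^0,\zeta\}$. If $F-\Pi$ has weight at most $\nu$, then its component $Y$ of weight $\nu$ lies in $\cA$, and
\begin{equation}\label{E:scatter}
\chi_\sigma\{Y,\sigma\}+d\,Z\zeta^{d-1}\omega(\sigma),\qquad
\bar\chi_{\ts}\{Y,\ts\}+d\,Z\tz^{d-1}\bar\omega(\ts)
\end{equation}
are polynomials in $\sigma$ and $\ts$. If $F-\Pi$ has weight greater than $\nu$, or $\Pi=0$, or $H=H^e$, the same holds with $\omega=\bar\omega=0$ for the top part $Y$ of $F-\Pi$.
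\end{proposition}

\begin{proof}
Since $\{H^e,\Pi\}=0$, we have $\{H,F-\Pi\}+\{H-H^e,\Pi\}\equiv0$ modulo $H$, and the second term has weight at most $\nu-2$. So $Y$ is constant along lines. By Lemma~\ref{L:flat} we can change $F$ by a multiple of $H$ so that $Y\in\cA$, and then $\{H^0,Y\}=0$ identically. The terms of weight $\nu-2$ give
\begin{equation}\label{E:next}
\{H^0,Y'\}+\{H^1,Y\}+\{H',\Pi^0\}\equiv0\pmod{H^0}.
\end{equation}
Here $Y'$ is the next component of $F-\Pi$, $H^1$ is the component of $H$ of weight $-1$, and $H'$ is the component of $H-H^e$ of weight $-1-d$. In the remaining cases of the statement the last term is absent.

Integrate each homogeneous term of \eqref{E:next} along a line over $|\lambda|\le T$, and keep the constant term of the expansion as $T\to\infty$. The first bracket gives a polynomial in $b$ and $n$, hence a polynomial in $\sigma$ and $\ts$. The other two give the brackets of $Y$ and $\Pi^0$ with the corresponding components of the integral $S$ of the linear part of $H$.

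This linear part is $-2E^2(\xi+\bar\xi)-2EA\cdot p$, with $\xi=\sum Q_l(x)r^{-2l-1}$ and $\operatorname{curl}A=\im\nabla(\xi-\bar\xi)$. The integral of $M/|x-c|$ is, up to a constant, $-M$ times the logarithm of the squared distance $-(\sigma-c\cdot m(\zeta))(\ts-c\cdot m(\tz))/\delta^2$ from $c$ to the line. By linearity,
\[
\int\xi\,d\lambda=\chi(\sigma,\zeta)+\chi(\ts,\tz)+M\log\delta^2
\]
in general. The integral of $A\cdot n$ is the harmonic conjugate, in the variable $b$, of the integral of $\im(\xi-\bar\xi)$. So for a suitable choice of orientation, which only exchanges $\xi$ and $\bar\xi$,
\[
S=-4E^2\big(\chi(\sigma,\zeta)+\bar\chi(\ts,\tz)+M\log\delta^2\big).
\]
Hence the sum of the two expressions \eqref{E:scatter} is a polynomial in $\sigma$ and $\ts$. The first expression is polynomial in $\ts$ and the second is polynomial in $\sigma$, so each is polynomial in both.
\end{proof}

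\begin{lemma}\label{L:system}
Let $Y$ be a rational function on the space of lines, and let $Z\ne0$ be a function of $E$ and $L$.
\begin{enumerate}
\item[(i)] If $\{Y,\sigma\}=\{Y,\ts\}=0$, then $Y$ is a function of $E$ and $J_2$.
\item[(ii)] If $\{Y,\sigma\}=Z\tau(\sigma)$ and $\{Y,\ts\}=Z\tilde\tau(\ts)$, then $\tau=\tilde\tau$ is an affine function.
\item[(iii)] The equations $\{Y,\sigma\}=Z\zeta^2\sigma$, $\{Y,\ts\}=Z\tz^2\ts$ have no solution.
\end{enumerate}
\end{lemma}

\begin{proof}
Use the coordinates $(\sigma,\zeta,\tz,L)$. By \eqref{E:brackets}, $\{Y,\sigma\}=-\delta^2D_1Y/E$ and $\{Y,\ts\}=\delta^2D_2Y/E$, where
\[
D_1=\partial_{\tz},\qquad D_2=\partial_\zeta+2L\delta\,\partial_\sigma,\qquad[D_1,D_2]=-2L\partial_\sigma .
\]
This gives (i). The system $D_1Y=a$, $D_2Y=b$ implies
\begin{equation}\label{E:compat}
D_1(D_1b-D_2a)+2L\,\partial_\sigma a=0,
\end{equation}
and a common factor depending on $E$ and $L$ may be omitted. For $a=-\tau/\delta^2$ and $b=\tilde\tau/\delta^2$, equation \eqref{E:compat} becomes
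\[
\tau(\sigma)=\tilde\tau(\ts)+(\sigma-\ts)\tilde\tau'(\ts)+\tfrac23(\sigma-\ts)^2\tilde\tau''(\ts).
\]
So $\tau=\tilde\tau$ and $\tau''=0$. For $a=-\zeta^2\sigma/\delta^2$ and $b=\tz^2\ts/\delta^2$ we get $D_1b-D_2a=2L(\zeta^2/\delta-\tz)$, and the left side of \eqref{E:compat} equals $-2L\ne0$.
\end{proof}

\begin{lemma}\label{L:osc}
Suppose that the end is not axisymmetric. Suppose also that at each of uncountably many base points some integral of rank $k$ has top part $E^{k-j}J_2^j$ with $j\ge1$, and that either $j=k$, or neither $\chi_\sigma$ nor $\bar\chi_{\ts}$ is rational there. Then there is an algebraic function $V(\zeta)$ with $V'''\not\equiv0$ such that $q_l$ and $\bar q_l$ are constant multiples of $V^l$ for all $l$.
\end{lemma}

\begin{proof}
At such a base point apply Proposition~\ref{P:scatter} with $e\cdot m(\zeta)=1$, $d=1$ and $\Pi=E^{k-j}J_2^j$. Then $Z\ne0$ is a function of $E$ and $L$. We claim that
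\[
\{Y,\sigma\}=Z(a\sigma+b),\qquad\{Y,\ts\}=Z(a\ts+b)
\]
with constants $a$, $b$. If $j=k$, then $Y$ has weight $2k-1$, so it is a combination of $J_2^{k-1}J_1$ and $J_2^{k-1}p_2$, and the claim is immediate. Otherwise note that $\chi_\sigma\{Y,\sigma\}/Z+\omega$ is rational in $\sigma$ while $\chi_\sigma$ is not. Comparing two values of the other variables shows that $\{Y,\sigma\}/Z$ depends only on $\sigma$. The same holds for $\ts$, and Lemma~\ref{L:system}(ii) proves the claim.

Now \eqref{E:scatter} says that $(a\sigma+b)\chi_\sigma+\omega$ and its barred analogue are constant. That is,
\[
q_l'=l(aq_l+bq_{l-1}),\qquad\bar q_l'=l(a\bar q_l+b\bar q_{l-1}),\qquad l\ge1,
\]
at the base point. Since $q_1+\bar q_1=0$ and $M\ne0$, we get $b=0$. Some $q_l$ with $l\ge1$ is not identically zero, because the end is not axisymmetric. Put $V=q_l^{1/l}$ for this $l$. The relations hold at uncountably many points, so all $q_l$ and $\bar q_l$ are multiples of $V^l$. If $V'''\equiv0$, then $V=e\cdot m(\zeta)$ for a vector $e$. Comparing $Q_l$ with $\bar Q_l$ shows that $e$ is proportional to a real vector, and the end would be axisymmetric by Lemma~\ref{L:normal}.
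\end{proof}

In the situation of this lemma, choose a base point with $V\ne0$ and $V'''\ne0$, and normalize $V(0)=1$. The vector $e$ for which $e\cdot m(\zeta)$ is the quadratic Taylor polynomial of $V$ has contact $3$, and
\begin{equation}\label{E:omega}
\omega=-\tfrac16V'''(0)(\sigma\chi_\sigma+M),\qquad\bar\omega=-\tfrac16V'''(0)(\ts\bar\chi_{\ts}+M).
\end{equation}
We call $e$ the \emph{osculating axis}.

\begin{proposition}\label{P:two}
Suppose that there is a reduced integral $F$. Then at all but countably many base points:
\begin{enumerate}
\item[(a)] $\chi_\sigma$ and $\bar\chi_{\ts}$ are rational functions;
\item[(b)] $B^{-i}$ is a polynomial in $w$ for some integer $i\ge1$.
\end{enumerate}
\end{proposition}

\begin{proof}
(a) The series $\chi_\sigma$ is rational exactly when the Hankel matrix $(q_{i+j})$ has finite rank, and the minors of this matrix are polynomials in $\zeta$. So if $\chi_\sigma$ is rational at uncountably many base points, it is rational at all of them, and by conjugation so is $\bar\chi_{\ts}$. We may therefore assume, for a contradiction, that both are irrational outside a countable set.

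Take a base point outside this set. Whenever the top part $Y$ of some $F-\Pi$ satisfies \eqref{E:scatter} with $\omega=\bar\omega=0$, both brackets vanish. By Lemma~\ref{L:system}(i), $Y$ is then a multiple of some $E^{k-j}J_2^j$, and we can lower the weight of $F-\Pi$ by adding a multiple of $E^{k-j}\ell_e^j$ to $\Pi$.

If the end is axisymmetric, take $e$ along the axis, so that $H=H^e$. The lowering can then be repeated until $F=\Pi$, whereas $F\notin\cT$.

If the end is not axisymmetric, subtract a multiple of $E^k$ from $F$ so that its top part $\Pi^0$ has $j\ge1$. Then Lemma~\ref{L:osc} applies. Choose a base point at which there is an osculating axis $e$, and lower the weight of $F-\Pi$ until it is at least three less than that of $\Pi^0$. By \eqref{E:scatter} and \eqref{E:omega}, the product
\[
\chi_\sigma\big(\{Y,\sigma\}-\tfrac12V'''(0)Z\zeta^2\sigma\big)
\]
and its analogue in $\ts$ are rational. So both expressions in parentheses vanish, contrary to Lemma~\ref{L:system}(iii).

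(b) On $T^*\cC$ the variables $w,\zeta,\pi,\mu$ have weights $0,-1,1,2$. For a function $V(\zeta)$ put $\ell_V=V\mu+V'w\pi$. The flat conformal Killing vectors restrict to $\cC$ as follows. The rotations give the $\ell_V$ with $V$ quadratic, and we normalize $\ell_e$ so that it restricts to $\ell_{e\cdot m}$. The dilation gives $w\pi$, and the translations of $x$ give $V\pi$ with $V$ quadratic. The translations of $y$ give combinations of $w^2\pi$, $w\mu$ and $\mu^2/\pi$ with coefficients polynomial in $\zeta$. Hence every flat conformal Killing tensor restricts to a polynomial in $w$.

For $V=(\zeta-c)^2$ we have $\ell_V=\mu(\zeta-c)(\hat\zeta-c)$, where $\hat\zeta=\zeta+2w\pi/\mu$. Hence a polynomial in $J$ restricts to a function of $\mu,\zeta,\hat\zeta$ that is symmetric in $\zeta$ and $\hat\zeta$.

Let $P$ be as in Proposition~\ref{P:residue}. We distinguish three cases.
\begin{enumerate}
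\item The end is axisymmetric. Take $e$ along the axis, and put $V=e\cdot m$.
\item The end is not axisymmetric, and $P$ vanishes on the null vectors. Put $c=0$ below.
\item Neither holds. At all but finitely many base points the top part of $F$ is a multiple of $J_2^k$, so Lemma~\ref{L:osc} supplies $V$. Take for $e$ the osculating axis.
\end{enumerate}
Put $F'=F_0-c\,\ell_e^k$ and $G'=G-c\,\ell_V^k$, with $c$ chosen so that $P-c\,\ell_e^k$ has no term $J_2^k$. In case 3, $c\ne0$. The function $G'$ commutes with $W$. Indeed $G$ does, by Proposition~\ref{P:residue}, and so does $\ell_V$, because $B(w,\zeta)=V^{-1}B(w/V,0)$ in cases 1 and 3.

Let $Y$ be the top part of $F'$, represented by a trace-free tensor, and let $2k-j$ be its weight. In case 3, if $F'=0$ or $j>3$, we set $j=3$ and $Y=0$ instead. In cases 1 and 2, $F'$ is a nonzero conformal Killing tensor of $h$. In case 3 it is one up to an error $\{(H-H^e)|_{E=0},\ell_e^k\}$ of weight at most $2k-6$. So $Y$ is always a flat conformal Killing tensor.

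The function $G'$ has weight at most $2k-j$, and its component of this weight is $Y-Y_*$. Here $Y_*=0$ unless $j=3$ in case 3, when
\[
Y_*=\tfrac16ckV'''(0)\,\mu^{k-1}(\zeta^3\mu+3\zeta^2w\pi)=\tfrac1{12}ckV'''(0)\,\mu^k(3\zeta^2\hat\zeta-\zeta^3).
\]
Since $Y-Y_*$ commutes with $\pi/B(w,0)$, there are constants $c_i$ with
\[
Y-Y_*=\sum_{i\le j}c_i\,\zeta^{j-i}\mu^{k-i}\pi^iB(w,0)^{-i}.
\]
The left side is polynomial in $w$. So each $c_iB^{-i}$ is a polynomial, and in particular $c_i=0$ for $i<0$.

If (b) fails, then $Y=Y_*+c_0\zeta^j\mu^k$. This is invariant under dilations, so it is a component of $P-c\,\ell_e^k$ and is symmetric in $\zeta$, $\hat\zeta$. That forces $Y_*=0$. Then $Y\ne0$, so $c_0\ne0$, and symmetry gives $j=0$. This contradicts the choice of $c$.
\end{proof}

\begin{theorem}\label{T:axi}
An end that has a $t$-independent integral outside $\cT$ is axisymmetric. Moreover, there are a real number $a$ and an integer $n\ge0$ such that, for null vectors $m$ whose component along the axis is $1$,
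\begin{equation}\label{E:family}
\alpha=M(w-\im a)^{-1/2-n}(w+\im a)^n .
\end{equation}
\end{theorem}

\begin{proof}
Take a base point as in Proposition~\ref{P:two}. By \eqref{E:data}, the linear map from $-\chi_\sigma$ to $\alpha$ sends $(\sigma-c)^{-1}$ to $(w-c)^{-1/2}$, and it commutes with $\partial_c$. So by (a), both $\alpha$ and $\bar\alpha$ are nonzero finite sums of terms $(w-c)^{-1/2-j}$ with integers $j\ge0$. By (b), on every branch the orders of $B=\alpha\bar\alpha$ at finite points are nonpositive, and they add up to $-1$.

If $\alpha$ and $\bar\alpha$ have a common singular point $c$, it exhausts this sum, and $\alpha=\bar\alpha=M(w-c)^{-1/2}$. Otherwise $B$ has half-integral order, hence order $-\frac12$, at each singular point of either factor. So $\alpha$ has exactly one singular point $c_1$ and $\bar\alpha$ exactly one, $c_2$, and $\alpha$ can vanish only at $c_2$. In both cases
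\[
\alpha=M(w-c_1)^{-1/2-n}(w-c_2)^n,\qquad\bar\alpha=M(w-c_2)^{-1/2-n}(w-c_1)^n
\]
for some $n\ge0$. From $q_1+\bar q_1=0$ we get $c_2=-c_1$ and $c_1=q_1/((4n+1)M)$. One value of $n$ occurs at uncountably many base points, so these formulas hold for all $\zeta$. As $Q_1$ is $\im$ times a real linear form, all $Q_l$ are invariant under the rotations about one real axis. Lemma~\ref{L:normal} completes the proof.
\end{proof}

It remains to exclude the members of the family \eqref{E:family} with $n\ge1$ and $a\ne0$.

\begin{proposition}\label{P:kerr}
An end that has a $t$-independent integral outside $\cT$ is a Kerr end.
\end{proposition}

\begin{proof}
By Theorem~\ref{T:axi} the end is axisymmetric. So near infinity it has Weyl coordinates \cite{Exact,CC}, in which
\[
h=e^{2\gamma}(d\rho^2+dz^2)+\rho^2d\vartheta^2,\qquad\xi=O(r^{-1}),\qquad d\xi=O(r^{-2}),
\]
and $\gamma=0$ on the axis. With $u=z+\im\rho$ and $v=z-\im\rho$, the field equations are
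\begin{equation}\label{E:weyl}
\xi_{uv}-\frac{\xi_u-\xi_v}{2(u-v)}=-\frac{2\bar\xi\xi_u\xi_v}{1-\xi\bar\xi},\qquad
\gamma_u=\frac{(u-v)\xi_u\bar\xi_u}{(1-\xi\bar\xi)^2},\qquad
\gamma_v=-\frac{(u-v)\xi_v\bar\xi_v}{(1-\xi\bar\xi)^2}.
\end{equation}
In the inverted Weyl coordinates $y$, the function $\eta=\xi/|y|$ is bounded and satisfies
\[
\Delta\eta=-2\bar\eta\,(\eta^2+2\eta\,y\cdot\nabla\eta+|y|^2\nabla\eta\cdot\nabla\eta)/(1-|y|^2\eta\bar\eta).
\]
The right side is bounded, so the singularity at $y=0$ is removable and $\eta$ is analytic. Thus $\eta$ and $\gamma$ are holomorphic in $U=1/u$ and $1/v$, and this chart is of the kind used in the definition of an end.

Expand $\xi=U^{1/2}(\alpha+U\beta+\cdots)$ and $\gamma=\gamma_0(v)+O(U)$, and define $w=v+O(1/v)$ by $dw=e^{2\gamma_0}dv$. On $U=0$ we have $X=-2B^{-1}\partial_w$, $|\partial_\vartheta|^2_{\tilde h}=-B^2/4$ and $\xi/\bar\xi=\alpha/\bar\alpha$, where $B=\alpha\bar\alpha$. By \eqref{E:cone}, the same three formulas hold for the function $\alpha$ of \eqref{E:data}. So after a translation of $z$, the present $\alpha(w)$ is given by \eqref{E:family}.

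For the Kerr metric with parameters $M$ and $a$, there are spheroidal coordinates $(s_1,s_2)$ in which \cite{Exact}
\[
\xi=\frac M{s_1-\im as_2},\qquad e^{2\gamma}=\frac{s_1^2-M^2+a^2s_2^2}{s_1^2-k^2s_2^2},\qquad
u+v=2s_1s_2,\qquad uv=s_1^2+k^2s_2^2-k^2,
\]
with $k^2=M^2-a^2$. As $u\to\infty$ we have $s_i\sim u^{1/2}t_i$, with $2t_1t_2=1$ and $v=t_1^2+k^2t_2^2$. This gives $w=t_1^2-a^2t_2^2$ and $\alpha=M(w-\im a)^{-1/2}$. By Lemma~\ref{L:normal}, our end is a Kerr end if $na=0$. We assume $n\ge1$ and $a\ne0$, and derive a contradiction.

\emph{The metric near $\cC$.} The equation for null covectors with $E=0$ and $\ell=1$ is $p_U+\Lambda/\pi=0$, where $\Lambda=e^{2\gamma-2\gamma_0}(1-Uv)^{-2}$. Denote $d/dw$ by a prime. Expanding \eqref{E:weyl} in $U$ gives
\begin{gather}
v''=2\alpha'\bar\alpha',\qquad\beta'=\tfrac12(v\alpha)'-\tfrac14(\alpha v'+4B\alpha'),\label{E:beta}\\
\log\Lambda=U\big(2v-\tfrac12B\big)+U^2\big(v^2+\tfrac14vB-\tfrac12B^2-\tfrac34(\alpha\bar\beta+\bar\alpha\beta)\big)+O(U^3).\label{E:Lambda}
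\end{gather}
Put $c=\im a$, $R=w^2-c^2$ and $\nu=4n+1$. Then $B=M^2R^{-1/2}$ and $\alpha'/\alpha=-(w+\nu c)/2R$. It follows that
\[
v=(1-a_1)w+a_1R^{1/2}+a_2R^{-1/2},\qquad a_1=-\frac{M^2(1+2\nu^2)}{6c^2},\qquad a_2=\frac{M^2(1-\nu^2)}6,
\]
and $2v-\frac12B=2(1-a_1)w+a_1(2R^{1/2}+c^2R^{-1/2})$. The last expression involves only $c$ and $a_1$. So if $\Lambda_K$ belongs to the Kerr metric with the same $a$ and with squared mass $M^2(1+2\nu^2)/3$, then
\[
\Lambda-\Lambda_K=U^2\varepsilon(w)+O(U^3).
\]

\emph{A consequence of the integral.} Some Fourier mode in $\vartheta$ of the given integral lies outside $\cT$. By Lemma~\ref{L:factor}, so does its product with its conjugate, which is invariant under rotations. Hence there is an invariant reduced integral $F$. Let $I$ and $I_K$ be the integrals of the flows of $\Lambda/\pi$ and $\Lambda_K/\pi$ that equal $\pi^2R(w)$ at $U=0$. By Proposition~\ref{P:residue}, $G$ is a function of $W$ and $\ell$, and its leading term is a polynomial in $J^2$ and $\ell$. So at $\ell=1$ we have $F_0=\Phi(I)$ for a nonconstant polynomial $\Phi$. The same argument applied to Carter's integral shows that $I_K$ is a Laurent polynomial in $\pi$. Therefore $\Phi(I)-\Phi(I_K)$ contains only finitely many powers of $\pi$.

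Give $U$ order $2$ and $\pi$ order $1$. To lowest order both flows are generated by $\partial_U-\pi^{-2}\partial_w$, and both $I$ and $I_K$ equal $I^0=\pi^2R(w_0)$, where $w_0=w+U/\pi^2$. Choose $\kappa$ with $\kappa'''=\varepsilon$, and put
\[
T=2\pi^5\big(\kappa(w_0)-\kappa(w)-(w_0-w)\kappa'(w)-\tfrac12(w_0-w)^2\kappa''(w)\big).
\]
Then $T$ vanishes at $U=0$ and $(\partial_U-\pi^{-2}\partial_w)T=U^2\varepsilon/\pi$. So $I-I_K=-\{I^0,T\}$ up to terms of order greater than $6$.

Let $I^i$ be the lowest positive power that occurs in $\Phi$. Then $(I^0)^{i-1}\{I^0,T\}$ contains only finitely many powers of $\pi$. Up to a Laurent polynomial in $\pi$, it equals
\[
2\pi^{2i+4}\big[R^{i-1}(5R'\kappa-2R\kappa')\big](w_0),
\]
so the function in square brackets is a polynomial. Thus $(\kappa R^{-5/2})'$ is a polynomial times $R^{-i-5/2}$. We conclude that the continuation of $\varepsilon$ to $w=c$ is meromorphic in $(w-c)^{1/2}$.

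\emph{The contradiction.} Near $w=c$ the functions $v$, $\alpha$, $\bar\alpha$ and $B$ are meromorphic in $(w-c)^{1/2}$. So is $\bar\beta$, because $\bar\alpha v'+4B\bar\alpha'$ is a holomorphic function plus half-integral powers of $w-c$. The part of $\alpha v'+4B\alpha'$ with integral powers is
\[
\alpha R^{-3/2}\big(a_1wR-a_2w-2M^2(w+\nu c)\big).
\]
Substitute $\tau=(w-c)/(w+c)$. The residue at $w=c$ becomes a nonzero multiple of the coefficient of $\tau^{n+1}$ in $(1-\tau)^{-3/2}(d_0+d_1\tau+d_2\tau^2+d_3\tau^3)$, where
\[
d_0=-16n^2+40n+24,\quad d_1=36(4n^2-2n-1),\quad d_2=36(4n^2+6n+1),\quad d_3=-8n(2n+7).
\]
This coefficient is $d_0b_{n+1}+d_1b_n+d_2b_{n-1}+d_3b_{n-2}$, where $b_j=(\frac32)_j/j!$ is increasing, and $b_j=0$ for $j<0$. It vanishes for $n=0$, so the Kerr metric has no logarithm in $\beta$. For $n\ge1$ it is positive, because $d_0\ge-16n^2$, $d_1\ge36n^2$, $b_{n+1}\le2b_n$ and $d_2>-d_3>0$. So $\beta$ contains a nonzero multiple of $\log(w-c)$. By \eqref{E:Lambda}, $\varepsilon$ contains a nonzero multiple of $\bar\alpha\log(w-c)$, which is impossible.
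\end{proof}

We now allow dependence on $t$.

\begin{theorem}\label{T:main}
On an end that is not a Kerr end, every conformal Killing tensor lies in $\cT$. That is, it is a multiple of a power of $\partial_t$ if the end is not axisymmetric, and a polynomial in $\partial_t$ and the axial Killing vector if it is. Moreover, there are no nonzero Killing spinors of type $(k,l)$ with $k\ne l$.
\end{theorem}

\begin{proof}
By Proposition~\ref{P:kerr}, all $t$-independent integrals lie in $\cT$. It remains to show that $\partial_t$ acts trivially on the finite-dimensional space of integrals of rank $k$.

Suppose that $\partial_tF=\lambda F$ with $F\ne0$. Rescale a ball of radius $r/2$ at distance $r$ to unit size. The rescaled metrics tend to the Minkowski metric as $r\to\infty$. By finite type, the vector $\Psi$ of derivatives of $F$ satisfies $|d\Psi|\le C|\Psi|$ in the rescaled coordinates, with $C$ independent of $r$. So $|\lambda|r\le C$, and $\lambda=0$. Thus $\partial_t$ is nilpotent.

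If $\partial_t$ is not zero, there is an integral $F=t\Pi+F'$ with $0\ne\Pi\in\cT$ and $F'$ independent of $t$. By Lemma~\ref{L:expansion}, $F'\in\cR[p,E]$. Then $NF'$ is a $t$-independent integral, so $NF'\in\cT$. Use an analytic chart in which $h$ differs from the Euclidean metric by $O(r^{-2})$, as in the first step of Lemma~\ref{L:normal}. In polar coordinates the equation $H=0$ reads
\[
p_r=\pm E(1+2M/r)+O(r^{-2}),
\]
with a remainder analytic in $1/r$, the angles and their momenta. So along outgoing and ingoing null geodesics the angles and momenta are analytic in $1/r$, and $t=\pm(r+2M\log r)+O(1)$, with no further logarithm. The coefficient of $\log r$ in $F$ must vanish. This gives $NF'=\pm2M\Pi$ for both signs, so $\Pi=0$, a contradiction.

The last assertion follows from Lemma~\ref{L:factor}.
\end{proof}

\begin{corollary}
On an end that is not a Kerr end, every Killing tensor is a polynomial in the metric and the Killing vectors. The geodesic flow of an end has four independent integrals polynomial in the momenta if and only if it is a Kerr end.
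\end{corollary}

\begin{proof}
A Killing tensor agrees on null covectors with an element of $\cT$. The difference is the metric times a Killing tensor of lower rank, and the first assertion follows by induction. Hence there are at most three independent polynomial integrals. For Kerr there are four \cite{Carter}.
\end{proof}

\section{Symmetries of massless free fields}\label{S:fields}

The massless free field equation of spin $s$ is $\nabla^{A_1A'}\phi_{A_1\cdots A_{2s}}=0$. We take $s=\frac12$ or $1$, since for higher spin the curvature imposes algebraic constraints on $\phi$ \cite{PR}. Coordinates on the prolonged equation are given by the points of spacetime and the symmetrized covariant derivatives of $\phi$ and $\bar\phi$. The total covariant derivative $D$ of the variable of order $j$ is the variable of order $j+1$ plus terms of order at most $j-1$ \cite{PR}.

Up to equivalence, a generalized symmetry of order $r$ is a smooth symmetric spinor function $\mathcal Q_{A_1\cdots A_{2s}}$ of the variables of order at most $r$ that satisfies $D^{A_1A'}\mathcal Q_{A_1\cdots A_{2s}}=0$; see \cite{PA}. Write $\mathcal L_t$ and $\mathcal L_\vartheta$ for the Lie derivatives along the stationary and axial Killing vectors.

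\begin{theorem}\label{T:fields}
Let $s=\frac12$ or $1$. On an end that is not a Kerr end, every generalized symmetry of order $r$ has the form
\[
\mathcal Q=\Pi(\mathcal L_t,\mathcal L_\vartheta)\phi+\varphi ,
\]
where $\varphi$ is a fixed solution and $\Pi$ is a complex polynomial of degree at most $r$. The argument $\mathcal L_\vartheta$ is absent if the end is not axisymmetric. Modulo the solutions $\varphi$, the real dimension of the space of these symmetries is $(r+1)(r+2)$ in the axisymmetric case and $2(r+1)$ otherwise.
\end{theorem}

\begin{proof}
We follow the analysis of leading terms in \cite{PA}. Let $\partial_j$ be the derivative with respect to the variables of order $j$ of $\phi$, in the direction $o^{2s+j}\bar o^j$. Let $\bar\partial_j$ be the corresponding derivative for $\bar\phi$. Applying $\partial_{r+1}$ and $\bar\partial_{r+1}$ to the determining equation gives $o^{A_1}\partial_r\mathcal Q_{A_1\cdots}=o^{A_1}\bar\partial_r\mathcal Q_{A_1\cdots}=0$. So
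\[
\partial_r\mathcal Q=o^{2s}S,\qquad\bar\partial_r\mathcal Q=o^{2s}T,
\]
where $S$ and $T$ are polynomials in $(o,\bar o)$ of bidegrees $(r,r)$ and $(r-2s,r+2s)$, and $T=0$ if $r<2s$. Next apply $\partial_r$ and $\bar\partial_r$ to the determining equation, and contract with $\bar o_{A'}$. This gives $p\cdot DS=p\cdot DT=0$, where $p=o\bar o$.

Suppose that $S$ depends on the jet variables, and let $j$ be the highest order that occurs. Differentiate $p\cdot DS=0$ with respect to the variables of order $j+1$, in a direction formed from a second null vector $p'$. We find that $p\cdot p'$ times the corresponding derivative of $S$ of order $j$ is zero, which is a contradiction. The same holds for $T$. So $S$ and $T$ are Killing spinors.

By Theorem~\ref{T:main}, $T=0$ and $S\in\cT$. Subtracting the corresponding polynomial in Lie derivatives of $\phi$ lowers the order of $\mathcal Q$. After finitely many steps $\mathcal Q$ is independent of the jet variables, and is therefore a solution. Distinct monomials in $\mathcal L_t$ and $\mathcal L_\vartheta$ have independent leading terms, which gives the dimensions.
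\end{proof}

\begin{remark}
For the real scalar wave equation, differentiating $D^aD_a\mathcal Q=0$ with respect to the variables of order $r+1$ gives $p\cdot DS=0$ directly. So Theorem~\ref{T:fields} holds for $s=0$ with real polynomials $\Pi$.
\end{remark}

\section{Applications to Maxwell's equations and the Dirac operator}\label{S:appl}

For $s=1$, multiplication of $\phi$ by $\im$ corresponds, up to sign, to the Hodge dual of the electromagnetic field $\mathcal F$. Theorem~\ref{T:fields} then takes the following form.

\begin{theorem}
On an end that is not a Kerr end, every generalized symmetry of Maxwell's equations is equivalent to
\[
\Pi_1(\mathcal L_t,\mathcal L_\vartheta)\mathcal F+\Pi_2(\mathcal L_t,\mathcal L_\vartheta)*\!\mathcal F+\mathcal F_0,
\]
where $\Pi_1$, $\Pi_2$ are real polynomials and $\mathcal F_0$ is a fixed solution. In particular, there are no chiral symmetries of any order.
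\end{theorem}

A massless Dirac field, after conjugation of one of its two chiral parts, is a pair $\boldsymbol\phi$ of fields of spin $\frac12$. The proof of Theorem~\ref{T:fields} applies to the pair, with $2\times2$ matrices $S$ and $T$ whose entries are Killing spinors.

\begin{theorem}
On an end that is not a Kerr end, every generalized symmetry of order $r$ of the massless Dirac equation is equivalent to $\Pi(\mathcal L_t,\mathcal L_\vartheta)\boldsymbol\phi$ plus a fixed solution, where $\Pi$ is a $2\times2$ matrix of complex polynomials of degree at most $r$.
\end{theorem}

As before, $\mathcal L_\vartheta$ is absent from both theorems when there is no axis. The exclusion of Kerr is necessary, since it has the second order symmetries of \cite{KMW,ABB}. Our results do not address ends of mass zero, or first integrals that are not polynomial in the momenta.

\end{document}
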